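\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{MSW}{Magyar--Stein--Wainger}
\newtheorem*{GN}{Gorodnik--Nevo}
\newtheorem*{decay}{Uniform decay}
\newtheorem*{AF}{The Approximation Formula}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Ergodic theorems for discrete spheres in $\SL_n(\Z)$]{Maximal and pointwise ergodic theorems for discrete spheres in $\SL_n(\Z)$}
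\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a spherical maximal theorem for $\SL_n(\Z)$, $n\ge7$. The averages are taken over the matrices whose entries have a prescribed sum of squares, and the probability preserving action is arbitrary. We determine the critical Lebesgue exponent asymptotically: it is $1+2n^{-2}+O(n^{-3})$. We also prove a pointwise ergodic theorem with a power rate, in which congruence conditions are the only obstruction to convergence. This extends the Gorodnik--Nevo ergodic theorem for $\SL_n(\Z)$ from balls to individual spheres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge3$, $G=\SL_n(\R)$ and $\Gamma=\SL_n(\Z)$, and write $\|g\|^2=\tr(g^Tg)$. For an integer $m\ge n$, the \emph{discrete sphere of level $m$} is
\[
\Sigma_m:=\{\gamma\in\Gamma:\|\gamma\|^2=m\}.
\]
Suppose that $\Gamma$ acts on a probability space $(\Omega,\nu)$, preserving $\nu$. When $\Sigma_m$ is not empty, we define the \emph{spherical averages} and their \emph{maximal function} by
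\[
A_mf(x)=\frac1{\#\Sigma_m}\sum_{\gamma\in\Sigma_m}f(\gamma^{-1}x),\qquad A_*f=\sup_{m}|A_mf|.
\]
For $n\ge4$ no $\Sigma_m$ is empty, by Lagrange's four square theorem applied to unipotent triangular matrices. We ask whether $A_*$ is bounded on $L^p(\Omega)$ for finite $p$, and whether $A_mf$ converges almost everywhere. Two dimensions govern the answer:
\[
N:=\tfrac12n(n-1)\qquad\text{and}\qquad D:=\tfrac12n(n+1)=N+n.
\]

\subsection{Previous results}
For the group $\Z^d$ the maximal problem was solved in \cite{MSW}.

\begin{MSW}
For $d\ge5$, the maximal function over the spheres $\{y\in\Z^d:|y|^2=m\}$ is bounded on $\ell^p(\Z^d)$ exactly when $p>d/(d-2)$.
\end{MSW}

\noindent
Magyar \cite{Magyar} proved the corresponding ergodic theorem, and Ionescu \cite{Ionescu} a restricted weak-type bound at the endpoint. On the semisimple side, Nevo and Stein \cite{NS} treated spheres in simple Lie groups of real rank one. For lattices in semisimple groups there is a general theory for balls \cite{GN}, which contains the following case.

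\begin{GN}
If the action of $\Gamma$ is ergodic, $1<p<\infty$ and $f\in L^p(\Omega)$, then the averages of $f$ over $\{\gamma\in\Gamma:\|\gamma\|^2\le t\}$ converge almost everywhere to $\int f\,d\nu$, with a power rate in $t$.
\end{GN}

\noindent
That theory compares a set of lattice points with its thickening in $G$, and so it does not isolate a single sphere. The difficulty is visible in the counting problem. Duke, Rudnick and Sarnak \cite{DRS} showed that
\begin{equation}\label{eq:DRS}
\#\{\gamma\in\Gamma:\|\gamma\|^2\le t\}=c_nt^N+O(t^{N-c})
\end{equation}
with positive constants $c_n$ and $c$. Blomer and Lutsko \cite{BL} obtained $c=\frac12+\frac1{2\sqrt2}+O(1/n)$; see \cite{CDK} for an improvement at almost all base points. These error terms exceed $t^{N-1}$, the average size of a sphere. We have found no maximal inequality or ergodic theorem for the spheres $\Sigma_m$ in the literature, for any $n\ge3$.

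\subsection{Summary of results}
Put
\[
r_n:=\max\Big\{\frac{n(n-3)}4,\ \frac{n(n-12)}2\Big\},\qquad p_n:=\frac{r_n}{r_n-1}.
\]

\begin{theorem}\label{thm:max}
Let $n\ge7$. If $p>p_n$, then $\|A_*f\|_p\le C_{n,p}\|f\|_p$ for every probability preserving action of $\Gamma$. If $1\le p\le N/(N-1)$, then $A_*$ is unbounded on $L^p$ for the linear action on $\T^n$.
\end{theorem}

Here $p_n\le7/6$, and both $p_n$ and $N/(N-1)$ equal $1+2n^{-2}+O(n^{-3})$.

Let $\Gamma(q)$ be the principal congruence subgroup of level $q$. We call the action \emph{congruence ergodic} if every $\Gamma(q)$ acts ergodically. All weakly mixing actions have this property, including the one on $\T^n$.

\begin{theorem}\label{thm:ergodic}
Let $n\ge7$ and $p_n<p<\infty$. There is $\eta=\eta(n,p)>0$ such that, for every probability preserving action and every $f\in L^p(\Omega)$,
\begin{equation}\label{eq:rate}
\Big\|\sup_{m\ge n}m^{\eta}\,|A_mf-C_mf|\Big\|_p\le C_{n,p}\|f\|_p ,
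\end{equation}
where $C_m$ is the operator in \eqref{eq:Cm}. For almost every $x$, the sequence $m\mapsto C_mf(x)$ is a uniform limit of periodic sequences. If the action is congruence ergodic, then $C_mf=\int f\,d\nu$, and so
\[
A_mf(x)=\int f\,d\nu+O_{f,x}(m^{-\eta})\qquad\text{for almost every }x.
\]
\end{theorem}

Convergence can fail without an assumption on congruences. For the action on $\SL_n(\Z/2\Z)$, let $f$ be the indicator of $\{x:\|x^{-1}\|^2\text{ is even}\}$. Then $A_mf$, evaluated at the identity, records the parity of $m$.

Along thin sets of levels the restriction on $p$ disappears.

\begin{corollary}\label{cor:sparse}
Let $n\ge7$ and let the action be congruence ergodic. Suppose that $\mathcal R$ is a set of levels with $\#(\mathcal R\cap[1,M])\lesssim_\eps M^\eps$ for all $\eps>0$. Then for every $1<p<\infty$, \eqref{eq:rate} holds for some $\eta>0$ with the supremum restricted to $\mathcal R$, and with a constant that also depends on $\mathcal R$.
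\end{corollary}

\begin{remark}
We do not decide the range $N/(N-1)<p\le p_n$, and we have no result for $n\le6$.
\end{remark}

The proofs use the circle method in the form given to it in \cite{MSW}. Since $\Gamma$ is not amenable, Calder\'on's transference principle \cite{Calderon} is unavailable, and there is no scalar multiplier to estimate. We use instead the identity
\begin{equation}\label{eq:bilinear}
\|\gamma_1\gamma_2\|^2=\tr(XY),\qquad X=\gamma_1^T\gamma_1,\quad Y=\gamma_2\gamma_2^T .
\end{equation}
The idea of factoring matrices to create bilinear forms in the circle method is due to Bourgain and Kontorovich \cite{BK}. We need an exact factorization of the whole sum over $\Gamma$. Lemma~\ref{lem:transfer} supplies one, and reduces every action to a finite problem about integral symmetric matrices.

The large sieve solves that problem for $p'<n(n-3)/4$. Two further estimates nearly double this range for large $n$. One concerns pairs of denominators, and uses a simple form of the Bourgain--Guth passage from linear to bilinear estimates \cite{BG}. The other expands a high moment of a sum of hyperplanes, in the manner of C\'ordoba \cite{Cordoba}. On the major arcs we use property (T) through induced representations, as in \cite{GN}. The union bound behind Corollary~\ref{cor:sparse} was used for thin sets of radii in $\Z^d$ by Hughes \cite{Hughes}.

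\subsection{Outline of the paper}
Section~\ref{sec:approx} states a Weyl-type bound and derives the Approximation Formula from it. Section~\ref{sec:dyadic} bounds the maximal function over a dyadic range of levels, and contains the proof of the Weyl-type bound. Section~\ref{sec:proofs} sums over the dyadic ranges.

\subsection{Notations}
From now on $n\ge7$. We write $e(t)=e^{2\pi it}$ and $\pi(\gamma)f(x)=f(\gamma^{-1}x)$. \emph{The letter $r$ always denotes the exponent conjugate to $p$.} Implicit constants may depend on $n$, $p$ and an arbitrarily small $\eps>0$, but never on the action. The letters $c,\delta,\eta$ denote small positive constants which may change from line to line.

The singular values of $g\in G$ are $s_1\ge\dots\ge s_n$. Haar measure is normalized so that $\Gamma\backslash G$ has volume one. In Cartan coordinates, its density with respect to $\prod_{i<n}ds_i/s_i$ is
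\begin{equation}\label{eq:Haar}
\lesssim\prod_{i<j}\frac{s_i}{s_j}=\prod_{j<n}(s_1\cdots s_j)^2 .
\end{equation}
Hence $\{\|g\|^2\le T\}$ has volume $O(T^N)$. For a small fixed neighbourhood $O$ of the identity the sets $O\gamma g$, $\gamma\in\Gamma$, are disjoint, and so are the sets $g\gamma O$. Therefore
\begin{equation}\label{eq:count}
\#\{\gamma:\|\gamma g\|^2\le T\}+\#\{\gamma:\|g\gamma\|^2\le T\}\lesssim T^N\qquad\text{uniformly in }g\in G.
\end{equation}

\section{The Approximation Formula}\label{sec:approx}

Let $M\ge4$ be a power of two, and write $m\sim M$ for $M\le m<2M$. Fix a smooth $w:\R\to[0,1]$, supported in $[1/2,4]$ and equal to $1$ on $[1,2]$. For $\alpha\in\T$ and measurable $I\subset\T$, set
\begin{gather*}
S(\alpha)=M^{-N}\sum_{\gamma\in\Gamma}w(\|\gamma\|^2/M)\,e(\alpha\|\gamma\|^2)\,\pi(\gamma),\\
B_m^I=M\int_Ie(-\alpha m)S(\alpha)\,d\alpha,\qquad B_*^If=\max_{m\sim M}|B_m^If|.
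\end{gather*}
We omit $I$ when $I=\T$. Thus $B_m=M^{1-N}\sum_{\gamma\in\Sigma_m}\pi(\gamma)$ for $m\sim M$.

\subsection{The minor arcs}
Let $R,K\ge1$ be powers of two with $RK\le M^{1/2}$. We say that $\alpha$ has \emph{type} $(R,K)$ if
\[
\alpha=a/q+\beta,\qquad(a,q)=1,\qquad R\le q<2R,\qquad K\le\max(1,M|\beta|)<2K.
\]
By Dirichlet's theorem every $\alpha$ has a type. Choosing one representation measurably for each $\alpha$, we partition $\T$ into sets $I_{R,K}$ with $M|I_{R,K}|\lesssim R^2K$.

\begin{lemma}[Weyl-type bound]\label{lem:Weyl}
If $n-1\le r<\infty$ and $\alpha$ has type $(R,K)$, then
\[
\|S(\alpha)\|_{p\to p}^r\lesssim R^{n-N}K^{2n-N}(RK)^\eps .
\]
\end{lemma}

This is proved in Section~\ref{sec:lemmas}, independently of the present section. Since $B_*^If\le M\int_I|S(\alpha)f|\,d\alpha$, it gives
\begin{equation}\label{eq:arc}
\|B_*^I\|_{p\to p}^r\lesssim R^{2r+n-N}K^{r+2n-N}(RK)^\eps\qquad\text{for }I\subset I_{R,K}.
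\end{equation}
The assumption $n\ge7$ means that $N\ge3n$. Hence both exponents are negative when
\begin{equation}\label{eq:range1}
n-1\le r<\tfrac12(N-n)=\tfrac14n(n-3).
\end{equation}
This range is not empty. Let $p_0=(n-1)/(n-2)$ be the exponent conjugate to $n-1$.

\subsection{The major arcs}
Let $P_q$ be the conditional expectation onto the $\Gamma(q)$-invariant functions. Define
\begin{gather*}
\cG(a/q)=\frac1{[\Gamma:\Gamma(q)]}\sum_{\gamma\in\Gamma/\Gamma(q)}e(a\|\gamma\|^2/q)\,\pi(\gamma)P_q,\\
J(\tau)=c_nN\int w(t)t^{N-1}e(\tau t)\,dt .
\end{gather*}
We use the following weak form of Theorem~1.1 of \cite{Oh}.

\begin{decay}
If $\Pi$ is a unitary representation of $G$ without nonzero invariant vectors, and $F,F'$ are $\SO(n)$-invariant vectors, then $|\langle\Pi(h)F,F'\rangle|\lesssim\|h\|^{-1/4}\|F\|\|F'\|$, with a constant depending only on $n$.
\end{decay}

\begin{lemma}\label{lem:major}
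We have $\|S(a/q+\beta)-J(M\beta)\cG(a/q)\|_{2\to2}\lesssim q^{n^2}(1+M|\beta|)M^{-c}$.
\end{lemma}

\begin{proof}
Put $\Psi(h)=M^{-N}w(\|h\|^2/M)e(\beta\|h\|^2)$. We claim that for any unitary representation $\sigma$ of $\Gamma$, with orthogonal projection $P^\sigma$ onto its invariant vectors,
\begin{equation}\label{eq:gap}
\Big\|\sum_\gamma\Psi(\gamma)\sigma(\gamma)-J(M\beta)P^\sigma\Big\|\lesssim(1+M|\beta|)M^{-c}.
\end{equation}
On invariant vectors this follows from \eqref{eq:DRS} by partial summation. So assume that $P^\sigma=0$. The representation $\Pi$ of $G$ induced from $\sigma$ then has no nonzero invariant vectors.

For $0<\theta<1$, let $\chi$ be a bi-$\SO(n)$-invariant probability density on $G$, supported where all singular values are $1+O(\theta)$, with $\|\chi\|_\infty\lesssim\theta^{-n^2}$. For a unit vector $v$, the function $F_v(g)=\sum_\gamma\chi(\gamma^{-1}g)\sigma(\gamma)v$ is an $\SO(n)$-invariant vector of $\Pi$ of norm $O(\theta^{-n^2})$. Unfolding gives
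\[
\int_G\Psi(h)\langle\Pi(h)F_v,F_{v'}\rangle\,dh=\sum_\gamma\langle\sigma(\gamma)v,v'\rangle\iint\Psi(g^{-1}\gamma g')\chi(g)\chi(g')\,dg\,dg'.
\]
The left side is $O(\theta^{-2n^2}M^{-1/8})$. On the right, $\|g^{-1}\gamma g'\|^2=(1+O(\theta))\|\gamma\|^2$. By \eqref{eq:count}, replacing each double integral by $\Psi(\gamma)$ costs $O(\theta(1+M|\beta|))$ in total. A small negative power of $M$ for $\theta$ gives \eqref{eq:gap}.

Now let $\sigma$ be the tensor product of $\pi$ with the permutation representation on $\ell^2(\Gamma/\Gamma(q))$. Its coefficient at $f\otimes\delta_1$ and $f'\otimes\delta_{\gamma_0}$ is $\mathbf 1_{\gamma\in\gamma_0\Gamma(q)}\langle\pi(\gamma)f,f'\rangle$. The same coefficient of $P^\sigma$ is $[\Gamma:\Gamma(q)]^{-1}\langle\pi(\gamma_0)P_qf,f'\rangle$. Multiply by $e(a\|\gamma_0\|^2/q)$ and sum over the cosets, of which there are at most $q^{n^2}$.
\end{proof}

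Let $M\to\infty$ with $a/q$ fixed and $\beta=0$. Since $J(0)>0$, Lemmas~\ref{lem:Weyl} and~\ref{lem:major} give
\begin{equation}\label{eq:Gauss}
\|\cG(a/q)\|_{p_0\to p_0}\lesssim q^{-(N-n)/(n-1)+\eps}\lesssim q^{-2-\delta}.
\end{equation}
We may therefore define the operator-valued singular series
\[
\fS_m=\sum_{q\ge1}\ \sum_{a\in(\Z/q\Z)^\times}e(-am/q)\,\cG(a/q)\qquad\text{on }L^{p_0}(\Omega).
\]

\begin{AF}
For $m\sim M$ we have
\begin{equation}\label{eq:AF}
B_m=c_nN(m/M)^{N-1}\fS_m+E_m,\qquad\Big\|\max_{m\sim M}|E_mf|\Big\|_{p_0}\lesssim M^{-\eta}\|f\|_{p_0}.
\end{equation}
\end{AF}

\begin{proof}
We may assume that $M$ is large. Let $P$ be a small power of $M$, and let $\mathfrak M$ be the union of the disjoint arcs $|\alpha-a/q|\le P/M$ with $q\le P$ and $(a,q)=1$. Its complement meets only those $I_{R,K}$ with $RK>P/2$. By \eqref{eq:arc} it contributes $O(P^{-\delta})$.

The difference in Lemma~\ref{lem:major} has norm $O(1)$ on $L^1$. By interpolation, replacing $S(\alpha)$ with $J(M\beta)\cG(a/q)$ on $\mathfrak M$ costs $O(P^{O(1)}M^{-c})$ on $L^{p_0}$. The resulting expression is
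\[
\sum_{q\le P}\sum_ae(-am/q)\,\cG(a/q)\int_{|\tau|\le P}J(\tau)e(-\tau m/M)\,d\tau .
\]
As $J$ is a Schwartz function, the integral is $c_nN(m/M)^{N-1}+O(P^{-1})$. By \eqref{eq:Gauss}, completing the sum over $q$ costs $O(P^{-\delta})$. Each of these errors is dominated pointwise by a function independent of $m$, so the maximum over $m$ costs nothing.
\end{proof}

\subsection{The size of a sphere}
The operator $\fS_m$ acts on constants as a scalar, which we call $\fS(m)$.

\begin{lemma}\label{lem:size}
For all $m\ge n$ we have $\fS(m)\asymp1$ and
\[
\#\Sigma_m=c_nN\fS(m)m^{N-1}+O(m^{N-1-\eta})\asymp m^{N-1}.
\]
\end{lemma}

\begin{proof}
The asymptotic formula is \eqref{eq:AF} with $f=1$, and $\fS(m)\lesssim1$ by \eqref{eq:Gauss}. Since no sphere is empty, it remains to bound $\fS(m)$ from below.

We have $\Gamma/\Gamma(q)=\SL_n(\Z/q\Z)$. By the Chinese remainder theorem, $\fS(m)=\prod_\ell\sigma_\ell(m)$ over primes $\ell$, where $\sigma_\ell$ is the density on $\Z_\ell$ of the image of Haar measure on $\SL_n(\Z_\ell)$ under $\gamma\mapsto\tr(\gamma^T\gamma)$. By \eqref{eq:Gauss}, $\sigma_\ell$ is continuous and $\sigma_\ell=1+O(\ell^{-1-\delta})$ uniformly. By compactness it suffices to show that $\sigma_\ell(m)>0$ for each $\ell$ and each $m\in\Z_\ell$.

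On upper unipotent matrices our map is $n+\sum_{i<j}x_{ij}^2$. Take $x_{12}=1$, and use four other entries to represent $m-n-1$ as a sum of squares in $\Z_\ell$. At this point the map takes the value $m$ and has nonzero derivative. The implicit function theorem gives $\sigma_\ell(m)>0$.
\end{proof}

The main term in Theorem~\ref{thm:ergodic} is
\begin{equation}\label{eq:Cm}
C_m:=\fS(m)^{-1}\fS_m .
\end{equation}
For $p_n<p<p_0$ it is extended to $L^p$ by continuity, which \eqref{eq:Smax} below permits.

\section{The dyadic maximal function is bounded for $p>p_n$}\label{sec:dyadic}

\begin{theorem}\label{thm:dyadic}
If $p_n<p\le\infty$, then $\|B_*\|_{p\to p}\lesssim1$ uniformly in $M$.
\end{theorem}

Besides Lemma~\ref{lem:Weyl} we need two estimates. The first improves \eqref{eq:arc} for large $r$ by treating the denominators together. The second loses a power of $M$, but holds for $r$ close to $N$.

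\begin{lemma}\label{lem:pairs}
If $RK\le M^{1/3}$ and $n-1\le r\le N$, then
\[
\|B_*^{I_{R,K}}\|_{p\to p}^r\lesssim(RK)^{r-N+3n+1+\eps}.
\]
\end{lemma}

\begin{lemma}\label{lem:moment}
If $r=N-n$, then $\|B_*\|_{p\to p}^r\lesssim M^{3n/2}$.
\end{lemma}

\subsection{Deduction of Theorem~\ref{thm:dyadic} from the lemmas}
In the range \eqref{eq:range1}, sum \eqref{eq:arc} over $R$ and $K$. Lemma~\ref{lem:size} gives the case $p=\infty$, and interpolation covers all $r<n(n-3)/4$. It remains to treat
\[
n\le r<\tfrac12n(n-12)=N-\tfrac{11}2n .
\]
Let $B_*^{\rm low}$ correspond to the union of the $I_{R,K}$ with $RK\le M^{1/3}$, and let $B_*^{\rm high}$ correspond to its complement. Since $r<N-3n-1$, Lemma~\ref{lem:pairs} shows that $B_*^{\rm low}$ is bounded on $L^p$.

Write $\|B_*^{\rm high}\|_{p\to p}^r=M^{\phi(r)}$. By the Riesz--Thorin theorem for $\ell^\infty$-valued operators, $\phi(r)/r$ is convex in $1/r$. Equivalently, $\phi$ is convex in $r$. At $r=n$, the right side of \eqref{eq:arc} is $(RK)^{3n-N+\eps}$. At $r=N-n$, we use $B_*^{\rm high}\le B_*+B_*^{\rm low}$ together with Lemmas~\ref{lem:pairs} and~\ref{lem:moment}. This gives
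\[
M^{\phi(n)}\lesssim M^{n-N/3+\eps},\qquad M^{\phi(N-n)}\lesssim M^{3n/2}.
\]
Our exponent is $r=\vartheta n+(1-\vartheta)(N-n)$ with $\vartheta>\frac{9n}{2(N-2n)}$. Consequently
\[
M^{\phi(r)}\lesssim M^{\frac{3n}2-\vartheta(\frac N3+\frac n2)+\eps}\lesssim1.\qed
\]

\subsection{Transference to symmetric matrices}
Let $\Sym$ be the $D$-dimensional space of real symmetric matrices, with $\langle X,Y\rangle=\tr(XY)$. Let $\cL$ be the lattice of integral matrices in $\Sym$, and $\cL^*$ its dual, so that $\cL\subset\cL^*\subset\frac12\cL$. Each $g\in G$ defines two norms, dual to one another:
\[
|W|_g=\|g^TWg\|,\qquad|W|_g^*=\|g^{-1}Wg^{-T}\|.
\]
We measure how far $g$ lies in the cusp by the left $\Gamma$-invariant function
\[
\rho(g)=\#\{W\in\cL^*:|W|_g\le1\}+\#\{W\in\cL^*:|W|_g^*\le1\}.
\]
Taking differences shows that a ball of radius $1/2$, for either norm, contains at most $\rho(g)$ points of $\cL^*$. We will often count lattice points by covering a set with such balls.

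\begin{lemma}\label{lem:cusp}
$\int_{\Gamma\backslash G}\rho(g)^{1/2}\,dg<\infty$.
\end{lemma}

\begin{proof}
An element of a Siegel set is $\operatorname{diag}(e^{t_1},\dots,e^{t_n})$ times a bounded matrix, where $\sum t_i=0$ and $t_i\ge t_{i+1}-O(1)$. Counting entry by entry,
\[
\rho(g)\lesssim\exp\Big(\frac12\sum_{i\le j}|t_i+t_j|\Big)\le\exp\Big(\frac{n+1}2\sum_i|t_i|\Big).
\]
The Haar density on the Siegel set is $\lesssim\exp(-\sum_{i<j}|t_i-t_j|)$. This is at most $\exp(-\frac n2\sum_i|t_i|)$, because $\sum_j|t_i-t_j|\ge n|t_i|$.
\end{proof}

Fix a factorization $M=T_1T_0T_2$ with real $T_i\ge1$, and a large constant $C_0=C_0(n)$. For $g,h\in G$ with $\|h\|^2\le C_0T_0$, put
\[
V_1=\{\gamma_1\in\Gamma:\|\gamma_1g\|^2\le C_0T_1\},\qquad V_2=\{\gamma_2\in\Gamma:\|(gh)^{-1}\gamma_2\|^2\le C_0T_2\}.
\]
Let $\mu_i$ be $T_i^{-N}$ times counting measure on $V_i$. By \eqref{eq:count}, both measures have mass $O(1)$. We abbreviate
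\[
\rho=\rho(g)+\rho(gh),\qquad\varpi=\frac{T_0^{(n-1)/2}}{s_1(h)\cdots s_{n-1}(h)}\gtrsim1 .
\]
To a function $k:\Z\to\mathbb C$ we attach an operator on $\Omega$ and a family of finite models:
\begin{align*}
\cK f&=\max_{m\sim M}\Big|M^{-N}\sum_\gamma w(\|\gamma\|^2/M)\,k(\|\gamma\|^2-m)\,\pi(\gamma)f\Big|,\\
\cK_{g,h}F(\gamma_1)&=\max_{m\sim M}\Big|\int k(\|\gamma_1\gamma_2\|^2-m)F(\gamma_2)\,d\mu_2(\gamma_2)\Big|.
\end{align*}

\begin{lemma}[Transference]\label{lem:transfer}
Let $1\le p<\infty$. If
\[
\|\cK_{g,h}\|_{L^p(\mu_2)\to L^p(\mu_1)}\le\Lambda\,\rho^{1/2}\varpi^{3/2}
\]
for all such $g,h$, then $\|\cK\|_{p\to p}\lesssim\Lambda\log^n(2T_1T_2)$.
\end{lemma}

\begin{proof}
\emph{Step 1: fixing the singular values.}
For $1\le j<n$ let $Q_j(x)=\|\wedge^jx\|^2$. These functions are submultiplicative, and $Q_j\asymp(s_1\cdots s_j)^2$. A smooth dyadic partition of unity writes $w(\|x\|^2/M)$ as a sum of functions
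\[
\psi(x)=w(Q_1(x)/M_1)\prod_{j=2}^{n-1}\chi(Q_j(x)/M_j).
\]
Here $\chi$ is a fixed bump function on $[1/2,2]$, $M_1=M$, and the $M_j$ are powers of two with $1\lesssim M_j\lesssim M^j$. Fix one $\psi$.

Put $t_i=\log T_i/\log M$ and $\Phi_i(x)=\prod_{j<n}\varphi(Q_j(x)/M_j^{t_i})$. Here $\varphi$ is a fixed smooth function with values in $[0,1]$, supported in $[C_0^{-1},C_0]$ and equal to $1$ on $[2C_0^{-1},C_0/2]$. Let $Z=\Phi_1*\Phi_0*\Phi_2$. For any $h_1,h,h_2\in G$,
\begin{equation}\label{eq:Z}
Z(h_1hh_2)=\iint\Phi_1(h_1u)\,\Phi_0(u^{-1}hv)\,\Phi_2(v^{-1}h_2)\,du\,dv .
\end{equation}
Suppose that $\psi(x)\ne0$, and write $x=\kappa b\kappa'$ with $\kappa,\kappa'\in\SO(n)$ and $b=\operatorname{diag}(s_1(x),\dots,s_n(x))$. Then $Q_j(b^t)\asymp M_j^t$ uniformly for $0\le t\le1$. Apply \eqref{eq:Z} to $(\kappa b^{t_1},b^{t_0},b^{t_2}\kappa')$. If $C_0$ is large, the integrand equals $1$ for $u,v$ in a fixed neighbourhood of the identity. Hence $Z\ge c$ wherever $\psi\ne0$.

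\emph{Step 2: the factorization is unique up to a compact set.}
With $x$ as above, suppose that $x=yz$, where $Q_j(y)\lesssim M_j^t$ and $Q_j(z)\lesssim M_j^{1-t}$ for all $j$. Write $y=\kappa b^tu$, so that $z=u^{-1}b^{1-t}\kappa'$. Let $u_i$ be the rows of $u$, and $u_i^*$ the columns of $u^{-1}$. Looking at the first $j$ rows of $b^tu$ and the first $j$ columns of $u^{-1}b^{1-t}$, we find
\[
\|u_1\wedge\dots\wedge u_j\|\lesssim1,\qquad\|u_1^*\wedge\dots\wedge u_j^*\|\lesssim1\qquad(1\le j\le n).
\]
The case $j=n$ holds because $\det u=1$. The two bases are dual, so $\pm u_j$ is the contraction of $u_1\wedge\dots\wedge u_j$ with $u_1^*\wedge\dots\wedge u_{j-1}^*$. Thus $u$ lies in a fixed compact subset of $G$.

Now let $h_1,h,h_2$ lie in the supports of $\Phi_1,\Phi_0,\Phi_2$, with $\psi(h_1hh_2)\ne0$. Suppose that the integrand in \eqref{eq:Z} is nonzero at $(u,v)$. Apply the last paragraph to $y=h_1$ and $y=h_1u$ with $t=t_1$, and to $y=h_1h$ and $y=h_1hv$ with $t=t_1+t_0$. It follows that $u$ and $v$ lie in a compact set $\mathcal C$ depending only on $n$.

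\emph{Step 3: separating the variables.}
Fix $h$ in the support of $\Phi_0$. On the supports of $\Phi_1$ and $\Phi_2$, the vectors
\[
\xi=\big(M_j^{-t_1}\wedge^j(h_1^Th_1)\big)_{j<n},\qquad\zeta=\big(M_j^{-t_2}\wedge^j(h_2h_2^T)\big)_{j<n}
\]
are bounded. Each $Q_j(h_1hh_2)/M_j$ is a bilinear form in $(\xi,\zeta)$ with bounded coefficients. For $u,v\in\mathcal C$, the quantities $Q_j(h_1u)/M_j^{t_1}$ and $Q_j(v^{-1}h_2)/M_j^{t_2}$ are linear forms in $\xi$ and in $\zeta$ with bounded coefficients.

Consequently $\psi(h_1hh_2)$, and the integral \eqref{eq:Z} restricted to $\mathcal C\times\mathcal C$, are smooth functions $\tilde\psi$ and $\tilde Z$ of $(\xi,\zeta)$. Their derivatives of each order are uniformly bounded on bounded sets. Choose a smooth $\iota:\R\to\R$ with $\iota(s)=1/s$ for $s\ge c$. By Steps 1 and 2, $\psi/Z=\tilde\psi\,\iota(\tilde Z)$ on the supports in question. Multiply the right side by a fixed cutoff and expand it in a Fourier series in $(\xi,\zeta)$. This gives
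\begin{equation}\label{eq:separate}
\Phi_1(h_1)\Phi_2(h_2)\frac{\psi}{Z}(h_1hh_2)=\sum_lc_l(h)\,a_l(h_1)\,b_l(h_2),
\end{equation}
with $|a_l|\le\Phi_1$, $|b_l|\le\Phi_2$ and $\sum_l\sup_h|c_l(h)|\lesssim1$.

\emph{Step 4: unfolding.}
We have $Z(\gamma)=\iint\Phi_1(h_1)\Phi_0(h)\Phi_2(h^{-1}h_1^{-1}\gamma)\,dh_1\,dh$. Write $h_1=\gamma_1g$, with $g$ in a fundamental domain $\mathcal F$ for $\Gamma\backslash G$, and write $\gamma=\gamma_1\gamma_2$. By \eqref{eq:separate}, any function $\Theta$ on $\Gamma$ satisfies
\[
\sum_\gamma\psi(\gamma)\Theta(\gamma)=\sum_l\int_{\mathcal F}\int_Gc_l(h)\Phi_0(h)\sum_{\gamma_1,\gamma_2}a_l(\gamma_1g)\,b_l((gh)^{-1}\gamma_2)\,\Theta(\gamma_1\gamma_2)\,dh\,dg .
\]
Take $\Theta(\gamma)=M^{-N}k(\|\gamma\|^2-m)f(\gamma^{-1}x)$. For fixed $l,g,h$, and for $z\in\Omega$, put $F_z(\gamma_2)=b_l((gh)^{-1}\gamma_2)f(\gamma_2^{-1}z)$. For every $m\sim M$, the inner sum is at most
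\[
T_0^{-N}\int\cK_{g,h}F_{\gamma_1^{-1}x}(\gamma_1)\,d\mu_1(\gamma_1)
\]
in absolute value. Apply H\"older's inequality in $\gamma_1$, and then substitute $z=\gamma_1^{-1}x$. The $p$th power of the $L^p(\Omega)$ norm of the last integral is
\[
\lesssim\int_\Omega\|\cK_{g,h}F_z\|_{L^p(\mu_1)}^p\,d\nu(z)\lesssim\big(\Lambda\rho^{1/2}\varpi^{3/2}\big)^p\|f\|_p^p .
\]

It remains to integrate. By Lemma~\ref{lem:cusp} and invariance, $\int_{\mathcal F}\rho^{1/2}dg\lesssim1$ for every $h$. Put $\lambda=\prod_{j<n}(M_j/M^j)$. Then $\int\Phi_0\lesssim T_0^N\lambda^{t_0}$ by \eqref{eq:Haar}, and $\varpi\lesssim\lambda^{-t_0/2}$ on the support of $\Phi_0$. So $\psi$ contributes $O(\Lambda\lambda^{t_0/4})$ to the norm of $\cK$.

If $t_0\ge1/2$, the sum over $\psi$ is bounded by a product of convergent geometric series. If $t_0<1/2$, then $M\le(T_1T_2)^2$, and there are only $O(\log^nM)$ terms.
\end{proof}

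\subsection{Proofs of Lemmas~\ref{lem:Weyl}, \ref{lem:pairs} and~\ref{lem:moment}}\label{sec:lemmas}
We keep the notation above, and define $X,Y\in\cL$ by \eqref{eq:bilinear}. The maps $\gamma_1\mapsto X$ and $\gamma_2\mapsto Y$ have fibres of bounded size, since $\Gamma\cap\SO(n)$ is finite. On $V_1$ and $V_2$, and for all $W\in\Sym$,
\begin{equation}\label{eq:norms}
|X|_g\le C_0T_1,\qquad|Y|_{gh}^*\le C_0T_2,\qquad|W|_{gh}\le C_0T_0|W|_g .
\end{equation}

We need the large sieve in the following form. For finitely many $\xi_i\in\Sym$,
\begin{equation}\label{eq:sieve}
\int\Big|\sum_ic_i\,e(\langle\xi_i,Y\rangle)\Big|^2d\mu_2\lesssim T_2^n\,\Delta\sum_i|c_i|^2,
\end{equation}
where
\[
\Delta=\max_i\#\{(i',W):W\in\cL^*,\ |\xi_i-\xi_{i'}-W|_{gh}\le1/T_2\}.
\]
To see this, choose a Schwartz function $\omega\ge0$ on $\Sym$ which is at least $1$ on the ball of radius $C_0$, and whose Fourier transform is supported in the unit ball. Majorize the integral by a sum over all $Y\in\cL$ with weight $T_2^{-N}\omega((gh)^{-1}Y(gh)^{-T}/T_2)$. Expand the square, apply Poisson summation, and use $2|c_ic_{i'}|\le|c_i|^2+|c_{i'}|^2$. The resulting factor is $T_2^{D-N}=T_2^n$.

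For a function $u$ on $V_1$, write
\[
\cE_\alpha u(\gamma_2)=\int u(\gamma_1)\,e(\alpha\langle X,Y\rangle)\,d\mu_1(\gamma_1).
\]

\begin{proof}[Proof of Lemma~\ref{lem:Weyl}]
Take $T_1=T_2=RK$, and apply \eqref{eq:sieve} to the points $\alpha X$. We must count the pairs $(E,W)\in\cL\times\cL^*$ with
\[
|E|_g\lesssim T_1,\qquad|\alpha E-W|_{gh}\le1/T_2 .
\]
Put $U=aE-qW\in\cL^*$, so that $\alpha E-W=U/q+\beta E$. By \eqref{eq:norms}, $|\beta E|_{gh}\lesssim K/T_2$. Hence $|U|_{gh}\lesssim qK/T_2\lesssim1$, which leaves $O(\rho)$ choices for $U$.

Fix $U$. Then $E$ determines $W$. Two admissible values of $E$ differ by $qW'$ for some $W'\in\cL^*$, and
\begin{equation}\label{eq:box}
|W'|_g\lesssim K,\qquad|W'|_{gh}\lesssim T_0 .
\end{equation}
When $K=1$, the second bound follows from the first. When $K>1$, it follows from $|q\beta W'|_{gh}\le2/T_2$ and $|\beta|\ge K/M$.

In an orthonormal eigenbasis of $hh^T$, \eqref{eq:box} says that the $(i,j)$ entry of $g^TW'g$ is $O(\min(K,T_0/(s_is_j)))$, where $s_i=s_i(h)$. All these bounds are $\gtrsim1$. The box they define is covered by
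\[
\lesssim K^n\prod_{i\le j<n}\frac{T_0}{s_is_j}=K^n\varpi^n
\]
balls of radius $1/2$. So \eqref{eq:box} has $O(\rho K^n\varpi^n)$ solutions, and $\Delta\lesssim\rho^2K^n\varpi^n$. Since $\mu_1$ has bounded mass, \eqref{eq:sieve} gives
\[
\|\cE_\alpha u\|_r^r\le\|\cE_\alpha u\|_\infty^{r-2}\|\cE_\alpha u\|_2^2\lesssim T_2^nT_1^{-N}\Delta\,\|u\|_r^r\lesssim R^{n-N}K^{2n-N}\rho^2\varpi^n\|u\|_r^r .
\]
For $k(s)=e(\alpha s)$ we have $\cK f=|S(\alpha)f|$, and $\cK_{g,h}$ is the modulus of the transpose of $\cE_\alpha$. As $2/r\le1/2$ and $n/r\le3/2$, Lemma~\ref{lem:transfer} applies and finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
Take $T_1=RK$ and $T_2=R^2K$. The hypothesis ensures that $T_1T_2\le M$. Let $\alpha=a/q+\beta$ and $\alpha'=a'/q'+\beta'$ have type $(R,K)$, and put $d=(q,q')$. We apply \eqref{eq:sieve} to the points $\alpha X+\alpha'X'$, indexed by $V_1\times V_1$. We must count the triples $(E,E',W)\in\cL\times\cL\times\cL^*$ with
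\[
|E|_g,\ |E'|_g\lesssim T_1,\qquad|\alpha E+\alpha'E'-W|_{gh}\le1/T_2 .
\]
This time put $U=aq'E+a'qE'-qq'W$. As before, $|U|_{gh}\lesssim R^2K/T_2=1$, so there are $O(\rho)$ choices for $U$. Given $U$, the matrix $E$ is determined modulo $(q/d)\cL^*$, so it has $O(\rho(Kd)^D)$ values. Given $U$ and $E$, two values of $E'$ differ by $q'W'$, where $W'\in\cL^*$ satisfies \eqref{eq:box}. Thus $\Delta\lesssim\rho^3(Kd)^DK^n\varpi^n$.

Interpolate \eqref{eq:sieve} with the trivial $L^\infty$ bound. If $u,u'$ have norm at most one in $L^r(\mu_1)$, we get
\begin{equation}\label{eq:product}
\|\cE_\alpha u\cdot\cE_{\alpha'}u'\|_{r/2}^{r/2}\lesssim T_2^nT_1^{-2N}\Delta\lesssim d^DR^{2n-2N}K^{3n-N}\rho^3\varpi^n .
\end{equation}

Now let $k(s)=M\int_{I_{R,K}}e(\alpha s)\,d\alpha$, so that $\cK=B_*^{I_{R,K}}$. Linearize $\cK_{g,h}$ by choosing a level $m(\gamma_1)$ for each $\gamma_1$, and apply the transpose to a function $u$ with $\|u\|_r=1$. The result is bounded pointwise by
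\[
F=\sum_{R\le q<2R}F_q,\qquad F_q=M\int_{I_q}|\cE_\alpha u_\alpha|\,d\alpha,\qquad u_\alpha(\gamma_1)=u(\gamma_1)e(-\alpha m(\gamma_1)).
\]
Here $I_q$ is the part of $I_{R,K}$ with denominator $q$, and $M|I_q|\lesssim RK$.

Put $H_d=\sum_{(q,q')=d}F_qF_{q'}$. Then $H_d^{1/2}\le\sum_{d\mid q}F_q$, so the divisor bound gives
\[
F^2=\sum_dH_d\le\Big(\max_dH_d^{1/2}\Big)\sum_d\sum_{d\mid q}F_q\lesssim R^\eps F\max_dH_d^{1/2}.
\]
Hence $\|F\|_r^r\lesssim R^\eps\sum_{d<2R}\|H_d\|_{r/2}^{r/2}$. There are $O(R^2/d^2)$ pairs $(q,q')$ in $H_d$. By Minkowski's inequality, \eqref{eq:product} and $r\le D$,
\begin{align*}
\|F\|_r^r&\lesssim R^\eps\sum_{d<2R}\Big(\frac{R^2K}d\Big)^rd^DR^{2n-2N}K^{3n-N}\rho^3\varpi^n\\
&\lesssim R^{r-N+3n+1+\eps}K^{r-N+3n}\rho^3\varpi^n .
\end{align*}
Since $r\ge n-1\ge6$, Lemma~\ref{lem:transfer} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Take $T_1=M^{1/n}$, $T_0=1$, $T_2=M/T_1$ and $k=M\mathbf 1_{\{0\}}$, so that $\cK=B_*$. The norm of $\cK_{g,h}$ is trivially $O(M)$, which is $O(\rho^{1/2})$ if $\rho>M^2$. Assume therefore that $\rho\le M^2=T_1^{2n}$.

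After linearization, the transpose of $\cK_{g,h}$ sends $u$ to
\[
F(\gamma_2)=M\int u(\gamma_1)\,\mathbf 1_{\langle X,Y\rangle=m(\gamma_1)}\,d\mu_1(\gamma_1).
\]
Since $r=N-n$ is an integer, we can expand $\|F\|_r^r$ as an integral over $r$-tuples from $V_1$. Suppose that the matrices $X_1,\dots,X_r$ of a tuple span a space of dimension $r-i$. Then $Y$ is confined to an affine subspace of dimension $D-r+i$. By \eqref{eq:norms} and covering, the admissible $\gamma_2$ have measure $O(\rho T_2^{n-r+i})$.

This bound is symmetric in the tuple. By the inequality of arithmetic and geometric means, we may replace the product of the $r$ values of $|u|$ by the $r$th power of the first value. Fix the first element, noting that $X_1\ne0$. Exactly $i$ of the later matrices lie in the span of their predecessors. That span has dimension at most $r-i$, so each such condition holds on a set of $\mu_1$-measure $O(\rho T_1^{r-i-N})=O(\rho T_1^{-n-i})$. As $T_2\le T_1^n$, we obtain
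\begin{align*}
\|F\|_r^r&\lesssim M^r\sum_{i<r}\rho\,T_2^{n-r+i}\big(\rho T_1^{-n-i}\big)^i\,\|u\|_r^r\\
&\le T_1^rT_2^n\,\rho\sum_{i<r}\rho^iT_1^{-i^2}\,\|u\|_r^r .
\end{align*}
Now $\rho^iT_1^{-i^2}\le\rho^{i-i^2/(2n)}\le\rho^{n/2}$ and $1+n/2\le r/2$. Also $T_1^rT_2^n\le M^{(3n-3)/2}$. So in all cases $\|\cK_{g,h}\|^r\lesssim M^{(3n-3)/2}\rho^{r/2}$, and Lemma~\ref{lem:transfer} gives the result.
\end{proof}

\section{Proofs of Theorems~\ref{thm:max} and~\ref{thm:ergodic}}\label{sec:proofs}

We first show that the main term is bounded over all levels at once:
\begin{equation}\label{eq:Smax}
\Big\|\sup_m|\fS_mf|\Big\|_p\lesssim\|f\|_p\qquad(p_n<p\le\infty).
\end{equation}
It suffices to treat bounded $f$. By \eqref{eq:Gauss}, $\sum_{q,a}|\cG(a/q)f(x)|$ is finite for almost every $x$. For such $x$ the sequence $\fS_mf(x)$ is a uniform limit of periodic sequences, and hence
\[
\sup_m|\fS_mf(x)|=\lim_{M\to\infty}\max_{m\sim M}|\fS_mf(x)|.
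\]
The bounds in \eqref{eq:AF} are summable over dyadic $M$, so $\max_{m\sim M}|E_mf|\to0$ almost everywhere. It follows that $\sup_m|\fS_mf|\lesssim\liminf_{M}B_*f$ almost everywhere. Fatou's lemma and Theorem~\ref{thm:dyadic} give \eqref{eq:Smax}.

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
Put $\mathcal D_Mf=\max|A_mf-C_mf|$, the maximum being over $m\sim M$ with $m\ge n$. Dividing \eqref{eq:AF} by $M^{1-N}\#\Sigma_m$ and using Lemma~\ref{lem:size}, we get
\[
\mathcal D_Mf\lesssim\max_{m\sim M}|E_mf|+M^{-\eta}\sup_m|\fS_mf|.
\]
Therefore
\begin{equation}\label{eq:Dp0}
\|\mathcal D_M\|_{p_0\to p_0}\lesssim M^{-\eta}.
\end{equation}
By Theorem~\ref{thm:dyadic}, Lemma~\ref{lem:size} and \eqref{eq:Smax}, the operators $\mathcal D_M$ are uniformly bounded on $L^p$ for every $p_n<p\le\infty$. Interpolation with \eqref{eq:Dp0} gives $\|\mathcal D_M\|_{p\to p}\lesssim M^{-2\eta}$ for $p_n<p<\infty$, with a new $\eta=\eta(n,p)>0$. Multiplying by $M^\eta$ and summing over dyadic $M$ proves \eqref{eq:rate}.

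The sequence $\fS(m)$ is a uniform limit of periodic sequences and is bounded below. So for bounded $f$, the sequence $C_mf(x)$ is such a limit for almost every $x$. The same holds for $f\in L^p$, by \eqref{eq:Smax} and density. Finally, in a congruence ergodic action $P_qf=\int f\,d\nu$ for every $q$, whence $\fS_mf=\fS(m)\int f\,d\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
For $p_n<p<\infty$, combine \eqref{eq:rate}, \eqref{eq:Smax} and $\fS(m)\gtrsim1$. The case $p=\infty$ is trivial.

For the negative statement, choose a point of $\T^n$ with trivial stabilizer. Given $M$, this point has a neighbourhood $F$ whose images $\gamma F$, for $\|\gamma\|^2\le M$, are disjoint. If $\gamma\in\Sigma_m$, then $A_*\mathbf 1_F\ge1/\#\Sigma_m$ on $\gamma F$. By Lemma~\ref{lem:size},
\[
\frac{\|A_*\mathbf 1_F\|_p^p}{\|\mathbf 1_F\|_p^p}\ge\sum_{n\le m\le M}(\#\Sigma_m)^{1-p}\gtrsim\sum_{n\le m\le M}m^{-(N-1)(p-1)}.
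\]
The right side is unbounded in $M$ when $p\le N/(N-1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sparse}]
By Theorem~\ref{thm:ergodic} we may assume that $1<p<p_0$. Restrict the maximum in $\mathcal D_M$ to $m\in\mathcal R$. Each operator $f\mapsto A_mf-\int f\,d\nu$ has norm at most $2$ on $L^1$. Replacing the maximum by a sum shows that the restricted operator has norm $O(M^\eps)$ on $L^1$. Interpolating with \eqref{eq:Dp0}, for $\eps$ small in terms of $p$, gives a negative power of $M$ on $L^p$. We conclude by summing over dyadic $M$ as before.
\end{proof}

\end{document}
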